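\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Gav}{G_{\mathrm{av}}}
\DeclareMathOperator{\Ip}{Im}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp mobility edge]{A sharp mobility edge for random Schr\"odinger operators with $\delta$-interactions in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schr\"odinger operator on $\R^3$ with $\delta$-interactions on $\Z^3$ and independent, identically distributed Cauchy coupling constants has a mobility edge at exactly $E=\pi^2$, provided the distribution is wide enough. Almost surely, the spectrum is the whole real line, it is pure point and dynamically localized in $(9,\pi^2)$, and it is purely continuous in $[\pi^2,\infty)$. The localization length diverges like $(\pi^2-E)^{-1/2}$. The main step is a localization theorem for the Lloyd model with dipolar hopping that is cut off at a large distance. Its disorder threshold does not depend on the cutoff, although the hopping ceases to be summable when the cutoff is removed.
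\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: The mobility edge}

A three-dimensional random Schr\"odinger operator is expected to have a \emph{mobility edge}. This is an energy in the interior of the spectrum with localized states on one side and extended states on the other, at which the localization length diverges as a power. To prove that there is one, both phases have to be controlled all the way to a common endpoint.

In this paper, we do so for the random $\delta$-interaction model (RDM) on $L^2(\R^3)$. Hislop, Kirsch, and Krishna proved localization for this model near the bottom of the spectrum \cite{hkk1}. They recently showed \cite{hkk} that generalized eigenfunctions vanishing on $\Z^3$ force dynamical delocalization at energies above $\pi^2$. Their work leaves open the spectral type above $\pi^2$, and whether localization actually ends there. For wide Cauchy distributions, we show that dense point spectrum extends up to $\pi^2$, that continuous spectrum begins at $\pi^2$, and that the critical exponent of the localization length is $\frac12$.

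Mobility edges have been established for the Anderson model on trees and random regular graphs of large degree \cite{AL,LL}, for certain quasiperiodic operators \cite{WXYZZ}, and for nonergodic models with decaying randomness \cite{KKO}. Much less is known for ergodic models with independent couplings in finite dimensions. Germinet, Klein, and Schenker \cite{GKS} proved a dynamical transition near the Landau levels. Trimmed Anderson models \cite{ES} can have both point spectrum and absolutely continuous spectrum \cite{KK}, the latter carried by a subspace on which the potential vanishes. A recent preprint of OpenAI \cite{OA1} proves that the weakly disordered Anderson model on $\Z^d$, $d\ge3$, has an interval of absolutely continuous spectrum and a separate interval of point spectrum. It does not treat the energies between them.

We know of no earlier ergodic model on $\Z^d$ or $\R^d$ with independent, identically distributed (iid) couplings in which an interval of point spectrum is proved to adjoin an interval of continuous spectrum.

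\subsection{The RDM with Cauchy couplings}\label{subsec:model}

The Hamiltonian is formally
\begin{equation}
H_\omega=-\Delta+\sum_{n\in\Z^3}\omega_n\,\delta(x-n).
\end{equation}

\noindent\textbf{Assumption C}: \emph{The $\omega_n$ are iid with density $\rho(t)=\frac{\lambda}{\pi}|t-\sigma|^{-2}$, where $\sigma=w+i\lambda$, $w\in\R$, and $\lambda>0$.}

\medskip

We use the definition of $H_\omega$ in \cite[Theorem III.1.1.1]{aghh} and \cite{hkk}. For $z\in\C\setminus\R$, the free resolvent has the kernel $R_0(x,y;z)=e^{i\sqrt z\|x-y\|}/(4\pi\|x-y\|)$, with $\Ip\sqrt z>0$. Define $\Phi_0(z):\ell^2(\Z^3)\to L^2(\R^3)$ by $\Phi_0(z)\delta_n=R_0(\cdot,n;z)$. Let $g(z)$ be the matrix on $\Z^3$ with off-diagonal entries $R_0(n,n';z)$ and diagonal entries $i\sqrt z/4\pi$. Then $H_\omega$ is the self-adjoint operator with resolvent
\begin{equation}\label{eq:krein0}
R_\omega(z)=R_0(z)+\Phi_0(z)\,\Gamma(z,\omega)^{-1}\,\Phi_0(\bar z)^*,\qquad \Gamma(z,\omega)=\omega^{-1}-g(z).
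\end{equation}

We will work with
\begin{equation}\label{eq:defG}
T(z)=-g(z)^{-1},\qquad G(z)=(\omega+T(z))^{-1}.
\end{equation}
Thus $G(z)$ is the Green's function of a lattice model with potential $\omega$ and energy-dependent hopping $T(z)$. For $n\ne n'$ one has $[\Gamma^{-1}]_{nn'}=-\omega_nG(z;n,n')\omega_{n'}$. We define the \emph{localization length} $\xi(E)$ by
\begin{equation}\label{eq:xi}
\frac1{\xi(E)}=-\limsup_{\|n\|\to\infty}\frac4{\|n\|}\log\Big(\limsup_{\eta\downarrow0}\E\,|G(E+i\eta;0,n)|^{1/4}\Big).
\end{equation}
Transport is measured, as in \cite{hkk}, by the averaged moments
\[
\mathcal M_{\psi,q}(\tau)=\frac1\tau\int_0^\infty e^{-t/\tau}\,\|\langle x\rangle^{q/2}e^{-itH_\omega}\psi\|^2\,dt .
\]

We write $P_\omega(\cdot)$ for the spectral projections of $H_\omega$, and $\chi_n$ for the indicator of the unit cube centered at $n$. The Euclidean norm is $\|x\|$. Lattice distances and $|n|$ refer to the maximum norm. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.

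\subsection{Summary of the main results}

\begin{thm}\label{thm:main}
There are absolute constants $\lambda_0,c,C>0$ such that the following holds under Assumption C whenever $\lambda\ge\lambda_0$. The spectrum of $H_\omega$ is almost surely equal to $\R$, and:
\begin{enumerate}
\item \emph{Localization up to $\pi^2$.} Almost surely, the spectrum in $(9,\pi^2)$ is pure point, with a basis of exponentially decaying eigenfunctions. For every $I=(9,b)$ with $b<\pi^2$,
\begin{equation}\label{eq:EDL}
\E\sup_{|f|\le1}\|\chi_nf(H_\omega)P_\omega(I)\chi_{n'}\|_2\le C_b\,e^{-c\sqrt{\pi^2-b}\,|n-n'|},
\end{equation}
the supremum being over Borel functions. In particular, $\mathcal M_{P_\omega(I)\psi,q}(\tau)$ is almost surely bounded in $\tau$, for all $q>0$ and all compactly supported $\psi\in L^2(\R^3)$.

\smallskip
\item \emph{Delocalization from $\pi^2$ on.} Almost surely, the spectrum in $[\pi^2,\infty)$ is purely continuous. Moreover, $P_\omega(A)=0$ for every Borel set $A\subset[\pi^2,\infty)$ of packing dimension less than $\frac15$, and $\mathcal M_{\psi,q}(\tau)\to\infty$ for all $q>0$ and all $\psi\neq0$ in the range of $P_\omega([\pi^2,\infty))$.

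\smallskip
\item \emph{Critical exponent.} For every $E\in(9,\pi^2)$,
\[
(\pi^2-E)^{-1/2}\le\xi(E)\le C\,(\pi^2-E)^{-1/2}.
\]
\end{enumerate}
\end{thm}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The essential point in part (1) is that $\lambda_0$ does not depend on $b$. As $E\uparrow\pi^2$, the hopping $T(E)$ develops a dipolar tail $|n|^{-3}$ out to the distance $(\pi^2-E)^{-1/2}$. This is the critical decay rate of Anderson \cite{And} and Levitov \cite{Lev}. The large disorder criterion of \cite{AM} involves $\sum_n|T(E;0,n)|^s$ with $s<1$, so at fixed $\lambda$ it stops short of $\pi^2$. We use instead that the hopping between well-separated regions has bounded \emph{trace norm} on all scales.

\item Part (2) holds for every $\lambda>0$. We do not prove that the continuous spectrum is absolutely continuous.

\item The Cauchy law is needed for averaging estimates that do not depend on the number of variables averaged. The compactly supported laws of \cite{hkk} are not covered. The number $9$ is only a convenient point in a spectral gap of the periodic operator with $\omega_n\equiv\infty$.
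\end{enumerate}
\end{remarks}

Several ideas come from earlier work. Exact averaging of Cauchy potentials is due to Lloyd \cite{Lloyd}, and lower bounds by subharmonicity go back to Herman \cite{Her}. Fractional moments of Hilbert--Schmidt norms were used in \cite{AENSS}, and our decoupling is modeled on that paper and on \cite{ASFH}. Absorbing sites, and their removal by averaging over a common phase, appear in OpenAI's proof of two-dimensional localization \cite{OA2}. Part (2) follows the resonant delocalization strategy of Aizenman and Warzel \cite{AW}, which builds on \cite{SW}. It is driven here by the generalized eigenfunctions of \cite{hkk}. Waves that avoid all scatterers are also studied in the physics literature as a source of superdiffusion \cite{HWRF}.

\section{The ingredients in the proof of the mobility edge}

We collect the tools here. The proofs of Propositions \ref{prop:below} and \ref{prop:above} are in Appendix \ref{app:periodic}, and that of Lemma \ref{lem:cauchy} is in Appendix \ref{app:cauchy}. Throughout, $s=\frac14$.

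\subsection{Reduction to a lattice model}

The matrix $g(z)$ is a convolution operator, with symbol $\hat g(z,p)=\sum_ng(z;n,0)e^{-ip\cdot n}$. The resolvent equation gives $g(z)-g(\zeta)=(z-\zeta)\Phi_0(\bar z)^*\Phi_0(\zeta)$, so that for $z=E+i\eta$,
\begin{equation}\label{eq:img}
\Ip\hat g(z,p)=\eta\sum_{j\in\Z^3}\big|\|p-2\pi j\|^2-z\big|^{-2}.
\end{equation}
For $\eta>0$, the operators $g(z)$ and $T(z)$ are therefore bounded, with strictly positive imaginary parts. In particular $G(z)$ is bounded, uniformly in $\omega$.

Let $H_*$ be the periodic operator obtained by setting $\omega_n^{-1}=0$ for all $n$ in \eqref{eq:krein0}. Let $R_*$ be its resolvent, and put $\Phi(z)=\Phi_0(z)T(z)$. Since $\Gamma^{-1}=T-TGT$, we have
\begin{equation}\label{eq:krein}
R_\omega(z)=R_*(z)-\Phi(z)G(z)\Phi(\bar z)^*.
\end{equation}
Substitution into the resolvent equation for $R_0$ gives, with $\Psi(z)=\Phi(z)G(z)$,
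\begin{equation}\label{eq:ident}
\begin{gathered}
T(z)-T(\zeta)=(z-\zeta)\Phi(\bar z)^*\Phi(\zeta),\qquad \Phi(z)-\Phi(\zeta)=(z-\zeta)R_*(z)\Phi(\zeta),\\
\Psi(z)-\Psi(\zeta)=(z-\zeta)R_\omega(z)\Psi(\zeta).
\end{gathered}
\end{equation}

Let $d\mu_n(t)$ be $(1+t^2)$ times the spectral measure of $H_\omega$ in the vector $\Psi(i)\delta_n$. By \eqref{eq:ident},
\begin{equation}\label{eq:mu}
-\Ip G(z;n,n)=\eta\,\|\Psi(z)\delta_n\|^2=\int\frac{\eta}{|t-z|^2}\,d\mu_n(t).
\end{equation}
The operators $G(z)$ and $T(z)$ have dense range. Hence the invariant subspace generated by the vectors $\Psi(i)\delta_n$ contains the range of every $\Phi_0(z)$. On its orthogonal complement $R_\omega=R_0$, by \eqref{eq:krein0}. Consequently,
\begin{equation}\label{eq:cyclic}
P_\omega(A)=0\quad\text{if $A$ is Lebesgue null and $\mu_n(A)=0$ for all $n$.}
\end{equation}
Formula \eqref{eq:krein0} also shows that $\chi_nR_\omega(i)$ is compact, so the RAGE theorem applies.

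\subsection{Cauchy averaging}

Let $A=A^{\top}$ be a bounded operator on $\ell^2(\Lambda)$. Assume either that $\Lambda$ is finite and $\Ip A\ge0$, or that $\Lambda=\Z^3$ and $A=T(z)$ with $\Ip z>0$. For a finite set $N\subset\Lambda$, let $\omega^N$ equal $\sigma$ on $N$ and $\omega$ elsewhere, and put
\[
G^N=(\omega^N+A)^{-1}.
\]
We call the sites of $N$ \emph{absorbing}. For finite $\Lambda$ the inverse exists almost surely, because the determinant is a polynomial in $\omega$ that does not vanish at $\omega\equiv\sigma$.

The variables $Z_n=(\omega_n-\sigma)/(\omega_n-\bar\sigma)$ are independent and uniformly distributed on the unit circle. We write $\E_D$ for the average over $(\omega_n)_{n\in D}$.

\begin{lemma}\label{lem:cauchy}
Let $N,D\subset\Lambda$ be finite.
\begin{enumerate}
\item[(a)] We have $\lambda\|1_NG^Nu\|^2\le|\Ip\langle u,G^Nu\rangle|$ for all $u$. In particular, $\|1_NG^N1_N\|\le1/\lambda$.
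\item[(b)] On $\ell^2(D\setminus N)$, let $Z=\operatorname{diag}(Z_n)$, and let $S$ be the compression of $1-2i\lambda G^{N\cup D}$. Then $\|S\|\le1$, and almost surely
\[
G^N=G^{N\cup D}-G^{N\cup D}XG^{N\cup D},\qquad X=2i\lambda(1-ZS)^{-1}Z.
\]
\item[(c)] If $u$ is nonrandom and supported in $D$, then $\E_D\|1_NG^Nu\|^2\le\|u\|^2/\lambda^2$.
\item[(d)] If the finite matrices $U,V$ do not depend on $(\omega_n)_{n\in D}$, and $\nu\in\{s,2s\}$, then
\[
\E_D\|UXV\|_2^\nu\le C\,(\lambda\|U\|_2\|V\|_2)^\nu ,
\]
with an absolute constant $C$.
\item[(e)] Let $\Lambda=\Z^3$ and $\Gav=(\sigma+T(z))^{-1}$. Then $\E\,G^N=\Gav$, and
\[
\E\log|G^N(n,n')|\ge\log|\Gav(n,n')|.
\]
\end{enumerate}
\end{lemma}

We record a consequence. By (b), $1_DG^N=(1_D-1_DG^{N\cup D}X)\,1_DG^{N\cup D}$. So for finite $\Lambda$, any $B'\subset\Lambda$, and any nonrandom matrix $W=W1_D$, parts (a) and (d) give
\begin{equation}\label{eq:open}
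\E_D\|WG^N1_{B'}\|_2^\nu\le C\,\|W\|_2^\nu\,\|1_DG^{N\cup D}1_{B'}\|_2^\nu,\qquad\nu\in\{s,2s\}.
\end{equation}
Applying this with $D=\{n\}$, and then to the transpose with $D=\{n'\}$, we find
\begin{equation}\label{eq:point}
\E\,(\lambda|G^N(n,n')|)^s\le C\,\E\,\big(\lambda|G^{N\cup\{n,n'\}}(n,n')|\big)^s\le C.
\end{equation}

\subsection{The hopping below and above $\pi^2$}

By an \emph{$\ell$-cube} we mean a lattice cube with $\ell^3$ sites.

\begin{prop}\label{prop:below}
The interval $(9,\pi^2)$ lies in the resolvent set of $H_*$, and $T(z)$ and $\Phi(z)$ continue analytically across it. Let $E\in(9,\pi^2)$ and $\kappa=\sqrt{\pi^2-E}\in(0,1)$. There are absolute constants $c,C>0$ such that:
\begin{enumerate}
\item[(a)] $T(E)$ is real symmetric and $\|T(E)\|\le8\pi^2$.
\item[(b)] If $1\le\ell\le1/\kappa$, the set $Q$ lies in an $\ell$-cube, and $\dist(Q,Q')\ge d\ge\ell$, then
\[
\|1_QT(E)1_{Q'}\|_1\le Ce^{-c\kappa d}.
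\]
\item[(c)] $\|\chi_n\Phi(E)\delta_{n'}\|\le C\kappa^{-1}e^{-c\kappa|n-n'|}$.
\end{enumerate}
Finally, $\Gav(E;0,n)$ is not $O(e^{-\kappa'\|n\|})$ for any $\kappa'>\kappa$.
\end{prop}

Above $\pi^2$ the spheres $\|p-2\pi j\|^2=E$ intersect. The generalized eigenfunctions of \cite{hkk} have their momenta on the circles of intersection. The symbol of $\Gav$ is discontinuous on these circles, and this makes its kernel far from summable.

\begin{prop}\label{prop:above}
Fix $E\in\R$ and $\sigma$, and let $z=E+i\eta$. There is $c>0$ such that for all sufficiently small $\eta>0$:
\begin{enumerate}
\item[(a)] $\|\Phi(z)u\|\ge c\|u\|$ for all $u$, and $-\Ip\Gav(z;0,0)\ge c$.
\item[(b)] If $E>\pi^2$ and $\Omega_\eta=\{x\ne0:|\Gav(z;0,x)|\ge c\eta^{4/5}\}$, then
\[
\sum_{x\in\Omega_\eta}|\Gav(z;0,x)|\ge c\,\eta^{-1/5}.
\]
\end{enumerate}
\end{prop}

\section{Proof of the main theorem: Localization up to $\pi^2$}\label{sec:loc}

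We fix $E\in(9,\pi^2)$ and write $T=T(E)$ and $\kappa=\sqrt{\pi^2-E}$. For finite $\Lambda$, let $T_\Lambda=1_\Lambda T1_\Lambda$ and $G_\Lambda^N=(\omega^N+T_\Lambda)^{-1}$. We assume $\lambda\ge8\pi^2\ge\|T\|$. Constants are absolute unless indicated otherwise.

\begin{thm}\label{thm:fm}
There are $\lambda_0,c,C>0$ such that for all $\lambda\ge\lambda_0$, all $E\in(9,\pi^2)$, and all finite sets $N\subset\Lambda$,
\[
\E\,\big(\lambda|G^N_\Lambda(n,n')|\big)^s\le Ce^{-c\kappa|n-n'|}.
\]
\end{thm}

The proof is an induction on scales for the transmission between two absorbing sets. Define
\begin{equation}\label{eq:F}
F(\ell,L)=\sup\ \E\,\big(\lambda\|1_BG^N_\Lambda1_{B'}\|_2\big)^s .
\end{equation}
The supremum is over all finite $\Lambda$ and all $B,B'\subset N\subset\Lambda$ such that $B$ lies in an $\ell$-cube and $\dist(B,B')\ge L$. It is finite by Lemma \ref{lem:cauchy}(a). If $B$ is only covered by $k$ such cubes, the expectation in \eqref{eq:F} is at most $kF(\ell,L)$.

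\subsection{Removing a trace class part of the hopping}

\begin{lemma}\label{lem:trace}
Let $B,B'\subset N\subset\Lambda$, and let $\widetilde G=(\omega^N+A)^{-1}$ for some real symmetric matrix $A$ on $\Lambda$. Let $t=1_Dt1_D$ be real symmetric, with $D\subset\Lambda$, and put $Y=\lambda\|1_B\widetilde G\,t\,G_\Lambda^N1_{B'}\|_2$. Then
\begin{align}
\E\,Y^s&\le(\|t\|_1/\lambda)^s,\label{eq:tr1}\\
\E\,Y^s&\le C(\|t\|_1/\lambda)^s\ \E\,\big(\lambda\|1_DG_\Lambda^{N\cup D}1_{B'}\|_2\big)^s.\label{eq:tr2}
\end{align}
\end{lemma}

\begin{proof}
Factor $t=W_1W_2$, with $W_1,W_2$ real matrices on $D$ and $\|W_i\|_2^2=\|t\|_1$. Then $Y\le\lambda Y_1Y_2$, where
\[
Y_1=\|1_B\widetilde GW_1\|_2,\qquad Y_2=\|W_2G^N_\Lambda1_{B'}\|_2=\|1_{B'}G_\Lambda^NW_2^\top\|_2 .
\]
Lemma \ref{lem:cauchy}(c), applied to the columns of $W_1$ and $W_2^\top$, gives $\E_DY_i^2\le\|t\|_1/\lambda^2$. This proves \eqref{eq:tr1}. For \eqref{eq:tr2}, use
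\[
\E_DY^s\le\lambda^s(\E_DY_1^{2s})^{1/2}(\E_DY_2^{2s})^{1/2}\le\|t\|_1^{s/2}(\E_DY_2^{2s})^{1/2},
\]
and bound the last factor by \eqref{eq:open} with $\nu=2s$.
\end{proof}

\subsection{Decoupling across a wall}

Let $\ell\le1/\kappa$ be a positive integer, and let $B,B'\subset N\subset\Lambda$. Suppose that $B$ lies in a $4\ell$-cube and that $\dist(B,B')\ge L\ge4\ell$. With $d(n)=\dist(n,B)$, we divide $\Lambda$ into
\[
\Lambda_1=\{d<\ell\},\quad D_1=\{\ell\le d<2\ell\},\quad D_2=\{2\ell\le d<3\ell\},\quad\Lambda_2=\{d\ge3\ell\}.
\]
Thus $B\subset\Lambda_1$ and $B'\subset\Lambda_2$, and the first three sets are covered by $10^3$ $\ell$-cubes. We write
\begin{equation}\label{eq:split}
T_\Lambda=\big(T_{\Lambda_1\cup D_1}\oplus T_{D_2\cup\Lambda_2}\big)+b+t,
\end{equation}
where
\[
b=1_{D_1}T1_{D_2}+\text{transpose},\qquad t=1_{\Lambda_1}T1_{D_2\cup\Lambda_2}+1_{D_1}T1_{\Lambda_2}+\text{transpose}.
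\]
Each block of $t$ joins two sets at distance at least $\ell$, so $\|t\|_1\le C$ by Proposition \ref{prop:below}(b). The matrix $b$ has large trace norm, but it acts inside the wall $D=D_1\cup D_2$. The next lemma shows that it costs no surface factor.

\begin{lemma}\label{lem:wall}
Let $\widetilde G=(\omega^N+T_\Lambda-t)^{-1}$. Then
\[
\E\,\big(\lambda\|1_B\widetilde G1_{B'}\|_2\big)^s\le C\,F(\ell,\ell)\,F(\ell,L-3\ell).
\]
\end{lemma}

\begin{proof}
We make the wall absorbing, and set
\[
K=(\omega^{N\cup D}+T_\Lambda-t)^{-1},\qquad K_0=(\omega^{N\cup D}+T_\Lambda-t-b)^{-1}.
\]
By \eqref{eq:split}, $K_0$ is block diagonal. Hence $1_BK_01_{B'}=0$, and
\[
U_1:=1_BK_01_D=1_BK_01_{D_1},\qquad U_2:=1_DK_01_{B'}=1_{D_2}K_01_{B'} .
\]
We have $\|b\|\le\lambda$ and $\|1_DK1_D\|\le1/\lambda$. The resolvent identities
\[
K=K_0(1-bK)=(1-Kb)K_0=K_0-K_0(b-bKb)K_0
\]
therefore give
\begin{gather*}
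\|1_BK1_D\|_2\le2\|U_1\|_2,\qquad\|1_DK1_{B'}\|_2\le2\|U_2\|_2,\\
\|1_BK1_{B'}\|_2\le2\lambda\|U_1\|_2\|U_2\|_2.
\end{gather*}
By Lemma \ref{lem:cauchy}(b), $\widetilde G=K-KXK$ with $X$ acting inside $D$. Lemma \ref{lem:cauchy}(d) now yields
\[
\E_D\big(\lambda\|1_B\widetilde G1_{B'}\|_2\big)^s\le C(\lambda\|U_1\|_2)^s(\lambda\|U_2\|_2)^s.
\]
The matrix $U_i$ depends only on the couplings in $\Lambda_i$, so the two factors are independent. Each is of the form \eqref{eq:F}, in the volumes $\Lambda_1\cup D_1$ and $D_2\cup\Lambda_2$ respectively. Their expectations are at most $4^3F(\ell,\ell)$ and $10^3F(\ell,L-3\ell)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fm}}

\emph{1. Scales up to $1/\kappa$.} Suppose first that $B=\{n\}$ and $n\notin B'$. Let $t$ consist of the off-diagonal entries of $T_\Lambda$ in row and column $n$, and let $\widetilde G=(\omega^N+T_\Lambda-t)^{-1}$. Then $\|t\|_1\le2\|T\|$ and $1_B\widetilde G1_{B'}=0$. The identity
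\begin{equation}\label{eq:res}
G^N_\Lambda=\widetilde G-\widetilde G\,t\,G^N_\Lambda
\end{equation}
and \eqref{eq:tr1} give $F(1,1)\le C_1\lambda^{-s}$.

Next take $t$ as in \eqref{eq:split}. By \eqref{eq:res}, Lemma \ref{lem:wall}, and \eqref{eq:tr1}, we have, after enlarging $C_1$,
\[
F(4\ell,4\ell)\le C_1\big(F(\ell,\ell)^2+\lambda^{-s}\big),\qquad\ell\le1/\kappa .
\]
If $4C_1^2\lambda^{-s}\le1$, it follows by induction that
\begin{equation}\label{eq:critical}
F(\ell,\ell)\le2C_1\lambda^{-s}\qquad\text{for all }\ell=4^k\le1/\kappa.
\end{equation}

\emph{2. Larger distances.} Fix the largest $\ell=4^k\le1/\kappa$, so that $\kappa\ell>\frac14$, and put $f_m=F(\ell,m\ell)$. By \eqref{eq:critical}, $f_m\le f_1\le2C_1\lambda^{-s}$ for all $m\ge1$.

Let $m\ge4$, let $B$ lie in an $\ell$-cube, and let $\dist(B,B')\ge m\ell$. Decompose the matrix $t$ of \eqref{eq:split} as $\sum_{j\ge2}t_j$, where $t_j$ contains the entries whose index in $D_2\cup\Lambda_2$ satisfies $j\ell\le d<(j+1)\ell$. By Proposition \ref{prop:below}(b), $\|t_j\|_1^s\le Ce^{-2aj}$ for an absolute constant $a>0$.

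The matrix $t_j$ acts inside $\{d<(j+1)\ell\}$. This set is covered by $Cj^3$ $\ell$-cubes, and its distance from $B'$ is at least $(m-j-1)\ell$. In \eqref{eq:res} we use Lemma \ref{lem:wall} for the first term, \eqref{eq:tr2} for the $t_j$ with $j\le m-2$, and \eqref{eq:tr1} for the remaining $t_j$. The result is
\[
f_m\le C_2\lambda^{-s}\Big(f_{m-3}+\sum_{j=2}^{m-2}j^3e^{-2aj}f_{m-j-1}+e^{-2am}\Big).
\]
Choose $\lambda_0$ so large that, in addition to the previous conditions,
\[
2C_1\lambda_0^{-s}\le e^{-3a},\qquad C_2\lambda_0^{-s}\Big(e^{3a}+\sum_{j\ge2}j^3e^{a-aj}+1\Big)\le1 .
\]
Then $f_m\le e^{-am}$ for all $m\ge1$, by induction.

For $|n-n'|\ge\ell$, the theorem follows from \eqref{eq:point} on taking $B=\{n\}$, $B'=\{n'\}$, and $m=\lfloor|n-n'|/\ell\rfloor$. For $|n-n'|<\ell\le1/\kappa$, it follows from \eqref{eq:point} alone. \qed

\subsection{Proof of Theorem \ref{thm:main}, part (1)}

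We pass from fractional moments to eigenfunction correlators, in the manner of \cite{Aiz}. For a finite cube $\Lambda$, define $H_\Lambda$ by setting $\omega_n^{-1}=0$ for $n\notin\Lambda$ in \eqref{eq:krein0}. Its resolvent is given by \eqref{eq:krein}, with $G(z)$ replaced by $G_\Lambda(z)=(\omega+T_\Lambda(z))^{-1}$.

The matrix $-G_\Lambda(z)$ is a Herglotz function that is meromorphic across $(9,\pi^2)$. Its poles $E_k$ in this interval are simple, with singular parts $Q_k/(E_k-z)$, where $Q_k\ge0$. The spectrum of $H_\Lambda$ in $(9,\pi^2)$ consists of these poles, and the eigenprojections are $\Phi(E_k)Q_k\Phi(E_k)^*$.

Fix $n,n'\in\Lambda$. By the Schur complement formula,
\[
G_\Lambda(z;n,n)=\frac1{\omega_n+\Sigma(z)},\qquad G_\Lambda(z;n',n)=\frac{\beta(z)}{\omega_n+\Sigma(z)},
\]
where $\Sigma$ and $\beta$ do not depend on $\omega_n$. If $Q_k(n,n)>0$, then $\Sigma(E_k)=-\omega_n$, $Q_k(n,n)=1/\Sigma'(E_k)$, and $Q_k(n',n)=\beta(E_k)Q_k(n,n)$. The change of variables $\omega_n=-\Sigma(E)$ therefore gives
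\begin{align*}
\E_{\{n\}}\sum_{E_k\in I}Q_k(n,n)^{1-s}|Q_k(n',n)|^s&=\frac\lambda\pi\int_I\frac{|\beta(E)|^s}{|\sigma+\Sigma(E)|^2}\,dE\\
&\le\frac1{\pi\lambda}\int_I\big(\lambda|G_\Lambda^{\{n\}}(E;n',n)|\big)^s\,dE .
\end{align*}
Here we used $|\sigma+\Sigma|\ge\lambda$. Since $Q_k\ge0$, we also have
\[
2|Q_k(n,n')|\le\big(Q_k(n,n)^{1-s}+Q_k(n',n')^{1-s}\big)|Q_k(n,n')|^s.
\]
Hence, by Theorem \ref{thm:fm},
\[
\E\sum_{E_k\in I}|Q_k(n,n')|\le Ce^{-c\sqrt{\pi^2-b}\,|n-n'|}.
\]
For $|f|\le1$, the norm $\|\chi_nf(H_\Lambda)1_I(H_\Lambda)\chi_{n'}\|_2$ is at most
\[
\sum_{E_k\in I}\ \sum_{x,y\in\Lambda}\|\chi_n\Phi(E_k)\delta_x\|\,|Q_k(x,y)|\,\|\chi_{n'}\Phi(E_k)\delta_y\| .
\]
By Proposition \ref{prop:below}(c), this proves \eqref{eq:EDL} for $H_\Lambda$, uniformly in $\Lambda$.

For $\Ip z>0$, the operators $G_\Lambda(z)$ are uniformly bounded, and the finitely supported vectors form a core for $\omega+T(z)$. So $G_\Lambda(z)\to G(z)$ strongly as $\Lambda\uparrow\Z^3$, and $H_\Lambda\to H_\omega$ in the strong resolvent sense. The Hilbert--Schmidt norm is lower semicontinuous under strong limits. Fatou's lemma thus gives \eqref{eq:EDL} with the supremum restricted to $f\in C_c(I)$. This restriction does not change the supremum, since every $f(H_\omega)P_\omega(I)$ is a strong limit of operators of the restricted kind.

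Summing \eqref{eq:EDL} against weights shows that, for some $\epsilon>0$, almost surely
\[
\sum_ne^{\epsilon|n|}\sup_{|f|\le1}\|\chi_nf(H_\omega)P_\omega(I)\chi_{n'}\|<\infty\qquad\text{for all }n'.
\]
Taking $f(E)=e^{-itE}$ bounds the moments. By the RAGE theorem, it also shows that the spectrum in $I$ is pure point. Taking $f=1_{\{E\}}$ shows that each eigenspace is spanned by exponentially decaying functions. Finally, we let $b\uparrow\pi^2$ along a sequence. \qed

\subsection{Proof of Theorem \ref{thm:main}, part (3)}

The function $z\mapsto G_\Lambda(z;0,n)$ is a linear combination of Herglotz functions. Transplanted to the disc, it lies in the Hardy space $H^s$. Hence $|G_\Lambda(z;0,n)|^s$ is at most the Poisson integral of its boundary values. The expected boundary values are bounded almost everywhere on $\R$, by \eqref{eq:point} and Fatou's lemma. On $(9,\pi^2)$ they obey Theorem \ref{thm:fm}. Letting $\Lambda\uparrow\Z^3$ and then $\eta\downarrow0$, we get
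\[
\limsup_{\eta\downarrow0}\E\,(\lambda|G(E+i\eta;0,n)|)^s\le Ce^{-c\kappa|n|}.
\]
Thus $\xi(E)\le C/\kappa$.

Conversely, Lemma \ref{lem:cauchy}(e) and Jensen's inequality give $\E|G(z;0,n)|^s\ge|\Gav(z;0,n)|^s$. If $\xi(E)<1/\kappa$, then $\Gav(E;0,n)=O(e^{-\kappa'\|n\|})$ for some $\kappa'>\kappa$. This contradicts Proposition \ref{prop:below}. \qed

\section{Proof of the main theorem: Delocalization above $\pi^2$}

In this section $\lambda>0$ is arbitrary, $\Lambda=\Z^3$, and $A=T(z)$ with $z=E+i\eta$. Constants may depend on $E$ and $\sigma$. We abbreviate $G^0=G^{\{0\}}$, $G^{0x}=G^{\{0,x\}}$, and $\|u\|_\Phi=\|\Phi(z)u\|$. Define
\[
\cN(z)=\|G^0\delta_0\|_\Phi^2,\qquad\gamma(E)=\limsup_{k\to\infty}\frac{\log\cN(E+i2^{-k})}{k\log2}.
\]
Neither quantity depends on $\omega_0$.

\subsection{Resonances with distant sites}

\begin{prop}\label{prop:res}
For each $E>\pi^2$, we have $\gamma(E)\ge\frac15$ almost surely.
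\end{prop}

\begin{proof}
\emph{1. Dependence on one coupling.} For $x\ne0$, put $t=G^{0x}(x,0)$, $S=1-2i\lambda G^{0x}(x,x)$, and $Z=Z_x$. By Lemma \ref{lem:cauchy}(b),
\begin{equation}\label{eq:rank1}
G^0\delta_0=G^{0x}\delta_0-\frac{2i\lambda tZ}{1-ZS}\,G^{0x}\delta_x,\qquad G^0(x,0)=t\,\frac{1-Z}{1-ZS}.
\end{equation}
Since $\Ip T(z)=\eta\,\Phi(z)^*\Phi(z)$, taking the imaginary part of $G^{0x}(x,x)$ gives
\begin{equation}\label{eq:flux}
1-|S|^2=4\lambda^2|t|^2+4\lambda\eta\|G^{0x}\delta_x\|_\Phi^2 .
\end{equation}

By \eqref{eq:rank1}, $(1-ZS)G^0\delta_0=v_0+Zv_1$, where $v_0=G^{0x}\delta_0$ and $v_1$ do not depend on $Z$. For fixed vectors in a Hilbert space,
\[
\PP\big(\|v_0+Zv_1\|<\epsilon(\|v_0\|+\|v_1\|)\big)\le C\epsilon,
\]
as one sees by projecting onto the longer one. Also $\epsilon\le|1-ZS|\le2$, except with probability $C\epsilon$. Let $\cN'$ be the value of $\cN$ after $\omega_x$ is resampled. It follows that, for $K\ge1$,
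\begin{equation}\label{eq:tight}
\PP\big(\|G^{0x}\delta_0\|_\Phi^2>K\cN\big)+\PP(\cN'>K\cN)\le CK^{-1/4}.
\end{equation}
By the Borel--Cantelli lemma, $\gamma(E)$ is almost surely unchanged when any one coupling is resampled. By Kolmogorov's zero-one law it is almost surely constant.

\emph{2. Good sites.} Suppose that this constant is less than $\frac15$. Then there is $\alpha\in(0,\frac15)$ such that $\PP(\cN>\eta^{-\alpha})\to0$ along $\eta=2^{-k}$. Fix $\epsilon>0$ with $4\epsilon<\frac15-\alpha$, and put $M=\eta^{-\alpha-\epsilon}$. For $x\in\Omega_\eta$, let $\mathcal G_x$ be the event that
\[
\|G^{0x}\delta_0\|_\Phi^2\le M,\quad\|G^{0x}\delta_x\|^2_\Phi\le M,\quad|1-S|\ge\eta^\epsilon,\quad|t|\ge\eta^\epsilon|\Gav(0,x)| .
\]
This event does not depend on $\omega_x$.

The first two conditions fail with probability $o(1)$, uniformly in $x$, by \eqref{eq:tight} and translation invariance. For the other two we use Lemma \ref{lem:cauchy}(a),(e) and Markov's inequality. The nonnegative variable $-\log(\lambda|G^{0x}(x,x)|)$ has bounded mean, by Proposition \ref{prop:above}(a). So the third condition fails with probability $o(1)$. For small $\eta$, the nonnegative variable $-\log(\lambda|t|)$ has mean at most $-\log(\lambda|\Gav(0,x)|)\le\log\frac1\eta$. So the fourth condition fails with probability at most $1/(1+\epsilon)$. Altogether, for small $\eta$,
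\begin{equation}\label{eq:good}
\PP(\mathcal G_x)\ge\epsilon/2,\qquad x\in\Omega_\eta .
\end{equation}

\emph{3. Tuning a good site to resonance.} Assume $\mathcal G_x$, and put $\tau=\lambda|t|$. By \eqref{eq:flux}, $\tau\le\frac12$. Also $\tau\ge c\eta^{4/5+\epsilon}\ge4\lambda\eta M$ for small $\eta$. So \eqref{eq:flux} gives $1-|S|\le3\tau$.

Write $S=|S|e^{-i\theta}$. Consider the values of $Z$ whose angular distance from $e^{i\theta}$ lies in $[\tau,4\tau]$, and whose angular distance from $1$ is at least $\tau$. They have probability at least $2\tau/\pi$. For these values,
\[
\tau/2\le|1-ZS|\le7\tau,\qquad|1-S|\le|1-ZS|+|1-Z|\le15\,|1-Z| .
\]
By \eqref{eq:rank1}, the event
\[
\mathcal R_x=\big\{\cN\le25M,\ \ \lambda|G^0(x,0)|\ge\eta^\epsilon/105\big\}
\]
then occurs. With \eqref{eq:good} and Proposition \ref{prop:above}(b), we obtain
\[
\sum_x\PP(\mathcal R_x)\ge c\,\eta^\epsilon\sum_{x\in\Omega_\eta}|\Gav(0,x)|\ge c\,\eta^{\epsilon-1/5}.
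\]
On the other hand, $\sum_x|G^0(x,0)|^2\le C\cN$ by Proposition \ref{prop:above}(a). So at most $CM\eta^{-2\epsilon}=C\eta^{-\alpha-3\epsilon}$ of the events $\mathcal R_x$ can occur simultaneously. The two bounds are incompatible as $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, part (2)}

Write $G(z;0,0)=(\omega_0+\Sigma(z))^{-1}$, where $\Sigma$ is a Herglotz function independent of $\omega_0$. Then $G^0(0,0)=(\sigma+\Sigma)^{-1}$, and taking imaginary parts gives
\[
\eta\,\cN=|\sigma+\Sigma|^{-2}\Ip\Sigma\le\lambda^{-2}\Ip\Sigma.
\]
By \eqref{eq:mu},
\begin{equation}\label{eq:local}
\mu_0([E-\eta,E+\eta])\le2\eta\,|G(z;0,0)|\le\frac{2\eta}{\Ip\Sigma}\le\frac2{\lambda^2\cN(z)}.
\end{equation}
The Poisson integral of the measure $\E_{\{0\}}\mu_0$ is a multiple of $\Ip(\sigma+\Sigma)^{-1}$, which is bounded. So this measure is absolutely continuous.

By Proposition \ref{prop:res} and Fubini's theorem, the set $\{E\ge\pi^2:\gamma(E)<\frac15\}$ is almost surely Lebesgue null. It does not depend on $\omega_0$, so it is almost surely $\mu_0$-null as well. By \eqref{eq:local}, almost surely
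\[
\limsup_{\eta\downarrow0}\frac{\log\mu_0([E-\eta,E+\eta])}{\log\eta}\ge\frac15\qquad\text{for $\mu_0$-almost every }E\ge\pi^2.
\]
A Borel set of positive measure on which the upper local dimension is at least $\frac15$ has packing dimension at least $\frac15$ \cite[Proposition 2.3]{Fal}. The same argument applies to every $\mu_n$. So \eqref{eq:cyclic} proves the assertion about $P_\omega(A)$. In particular there are no eigenvalues in $[\pi^2,\infty)$, and the moments diverge by the RAGE theorem.

It remains to identify the spectrum. By \eqref{eq:mu} and Lemma \ref{lem:cauchy}(e), the measure $\E\mu_0$ has the density $-\pi^{-1}\Ip\Gav(E+i0;0,0)$. This density is positive by Proposition \ref{prop:above}(a). Hence every open interval meets the spectrum with positive probability, and by ergodicity with probability one. This completes the proof of Theorem \ref{thm:main}. \qed

\appendix

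\section{Proof of the estimates on the hopping}\label{app:periodic}

\subsection{Ewald's formula}

Put $x=p/2\pi$, $\varepsilon=z/4\pi^2$, and $\mathcal Z(x,\varepsilon)=4\pi^2\hat g(z,p)$. By Poisson summation,
\[
\Theta(t,x):=\sum_{j\in\Z^3}e^{-t\|x-j\|^2}=\Big(\frac\pi t\Big)^{3/2}\vartheta(t,x),\qquad\vartheta(t,x)=\sum_{n\in\Z^3}e^{-\pi^2\|n\|^2/t}e^{2\pi in\cdot x}.
\]
For $z<0$, write $R_0(n,0;z)$ as the Laplace transform of the heat kernel, and use $i\sqrt z/4\pi=\int_0^\infty(e^{zt}-1)(4\pi t)^{-3/2}dt$. This gives
\begin{equation}\label{eq:heat}
\mathcal Z(x,\varepsilon)=\int_0^\infty\Big(e^{t\varepsilon}\Theta(t,x)-\Big(\frac\pi t\Big)^{3/2}\Big)dt .
\end{equation}
The formula persists for $\varepsilon<\min_j\|x-j\|^2$. Splitting the integral at $t=2$ yields
\begin{equation}\label{eq:ewald}
\mathcal Z(x,\varepsilon)=\sum_j\varphi(\|x-j\|^2-\varepsilon)+\mathcal B(x,\varepsilon),\qquad\varphi(y)=\frac{e^{-2y}}y,
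\end{equation}
with the entire function
\[
\mathcal B(x,\varepsilon)=\int_0^2\Big(\frac\pi t\Big)^{3/2}\big(e^{t\varepsilon}\vartheta(t,x)-1\big)\,dt-\sqrt2\,\pi^{3/2}.
\]
Formula \eqref{eq:ewald} continues $\hat g$ meromorphically in $(z,p)$. The function is real for real arguments, and its singular parts are the terms $(\|p-2\pi j\|^2-z)^{-1}$. By \eqref{eq:img}, it increases with real $z$ between poles.

\subsection{The gap below $\pi^2$}

\begin{lemma}\label{lem:gap}
For $9\le E\le\pi^2$ and real $x$, we have $|\mathcal Z(x,E/4\pi^2)|\ge\frac12$.
\end{lemma}

\begin{proof}
Here $0.2279<\varepsilon\le\frac14$. For $t\le2$ we have $|\vartheta-1|\le6.1\,e^{-\pi^2/t}\le0.044$. The function $t^{-3/2}e^{-\pi^2/t}$ increases on $(0,2]$. So replacing $\vartheta$ by $1$ changes $\mathcal B$ by at most $2(\pi/2)^{3/2}e^{1/2}\cdot0.044<0.3$. Next, $y\le e^y-1\le y+0.6y^2$ on $[0,\frac12]$, which gives
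\[
3.58\le\int_0^2(\pi/t)^{3/2}(e^{t\varepsilon}-1)\,dt\le4.34 .
\]
Since $7.87<\sqrt2\,\pi^{3/2}<7.88$, we conclude that $-4.6\le\mathcal B\le-3.2$.

\emph{Outside the spheres.} Suppose that $\|x-j\|^2>\varepsilon$ for all $j$. By Jacobi's triple product formula, $\Theta(t,\cdot)$ is smallest at $x_*=(\frac12,\frac12,\frac12)$. So \eqref{eq:heat} and \eqref{eq:ewald} give
\[
\mathcal Z(x,\varepsilon)\ge\mathcal Z(x_*,\varepsilon)\ge8\,\varphi(0.5221)-4.6>0.7 .
\]

\emph{Inside a sphere.} By symmetry we may assume that $\|x\|^2<\varepsilon$ and $x_1\ge x_2\ge x_3\ge0$. No pole is crossed when $\varepsilon$ is raised to $\frac14$, so it suffices to bound $\mathcal Z(x,\frac14)$ from above. Put $y_j=\|x-j\|^2-\frac14$ and $a=-y_0>0$. Then $y_{e_1}\ge1-2\|x\|-a\ge a$, and hence
\[
\varphi(y_0)+\varphi(y_{e_1})\le-\frac{2\sinh2a}a\le-4 .
\]
Since $x_2^2\le\frac18$ and $x_3^2\le\frac1{12}$,
\[
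y_{e_2}\ge2x_2^2-2x_2+\tfrac34\ge0.29,\qquad y_{e_3}\ge3x_3^2-2x_3+\tfrac34\ge0.42 .
\]
All remaining $y_j$ are at least $(\sqrt2-\frac12)^2-\frac14>0.42$. Moreover,
\[
\sum_{j\ne0}e^{-2y_j}\le e^{1/2}\,\Theta(2,x)-1\le2.4 .
\]
Therefore
\[
\sum_{j\ne0,e_1}\varphi(y_j)\le\frac{2.4}{0.42}+e^{-0.58}\Big(\frac1{0.29}-\frac1{0.42}\Big)<6.4,
\]
and $\mathcal Z\le-4+6.4-3.2=-0.8$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:below}}

Put $s_j=\|p-2\pi j\|^2-z$. In the plane wave basis, the Bloch fiber of $R_*(z)$ has the matrix
\[
\frac{\delta_{jj'}}{s_j}-\frac1{s_js_{j'}\,\hat g}.
\]
At real $z<\pi^2$, at most one $s_j$ vanishes, and the resulting singularity of this matrix is removable. By Lemma \ref{lem:gap}, no fiber has an eigenvalue in $(9,\pi^2)$. So this interval is in the resolvent set of $H_*$, and $T$ and $\Phi$ continue across it by \eqref{eq:ident}. Part (a) follows from the lemma, because $\hat T=-1/\hat g$.

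\emph{1. The symbol at complex momenta.} By symmetry it suffices to work near the chamber $\mathcal C=\{\pi\ge p_1\ge p_2\ge p_3\ge0\}$. Put
\[
k=p-\pi e_1,\qquad u=\kappa^2+k\cdot k,\qquad v=2\pi k_1,
\]
so that $s_0=u+v$ and $s_{e_1}=u-v$. For $p\in\mathcal C$ and all other $j$, we have $\|p-2\pi j\|^2\ge2\pi^2$. Thus
\begin{equation}\label{eq:twopole}
\hat g=h+\frac{2u}{u^2-v^2},\qquad\hat T=-\frac{u^2-v^2}{\cD},\qquad\cD=2u+h\,(u^2-v^2),
\end{equation}
where $h$ is analytic and bounded, uniformly in $E$, in the complex $1$-neighborhood of $\mathcal C$.

Fix $p\in\mathcal C$, and let $\varrho^2=\kappa^2+\|k\|^2=u$. By (a), $|u^2-v^2|\le8\pi^2|\cD|$. Hence $2\varrho^2\le(1+8\pi^2|h|)|\cD|$. On the complex ball of radius $\min(\varrho,1)$ about $p$, we have $|\nabla\cD|\le C\varrho$ and $|u\pm v|\le C\varrho$. So on a ball of radius $c\varrho$ about $p$,
\begin{equation}\label{eq:ball}
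|\cD|\ge c\varrho^2,\qquad|\hat T|\le C,\qquad|\hat T/s_j|\le C\varrho^{-1}\langle j\rangle^{-2}\quad(j\in\Z^3).
\end{equation}

The Fourier transform of $\Phi(E)\delta_0$ is $\hat T(p)/(p\cdot p-E)$. By \eqref{eq:ball}, it is analytic for $\|\Ip p\|<c\kappa$, and it is bounded there by $C\kappa^{-1}\langle p\rangle^{-2}$. The Paley--Wiener theorem gives (c).

\emph{2. Trace norms.} For $a\in\R^3$ with $\|a\|\le c\kappa/2$, let $T_a$ have the kernel $e^{a\cdot(x-y)}T(x,y)$. Its symbol is $\hat T(p+ia)$. Let $\mathcal X=\{\pi e_1,\pi e_2,\pi e_3\}$, regarded as a subset of the torus. By \eqref{eq:ball} and Cauchy's estimates,
\[
|\partial^\beta\hat T(p+ia)|\le C_\beta\dist(p,\mathcal X)^{-|\beta|}.
\]
A dyadic partition of unity gives $T_a=\sum_{m\ge0}T^{(m)}$. The symbol of $T^{(m)}$ is supported within distance $C2^{-m}$ of $\mathcal X$, and its derivatives of order $\beta$ are $O(2^{m|\beta|})$.

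We use the following elementary bound. If $B$ lies in a $2^m$-cube, and a convolution operator $Y$ has its symbol supported in a ball of radius $C2^{-m}$, then
\begin{equation}\label{eq:BS}
\|1_BY\|_1\le C\,(|B|\,2^{-3m})^{1/2}\|\hat Y\|_\infty .
\end{equation}
Indeed, let $x_0\in B$, and let $p_0$ be the center of the ball. Expanding $e^{i(p-p_0)\cdot(x-x_0)}$ into monomials writes $1_BY$ as a sum of rank one operators whose norms have a sum of this size.

For $2^m\ge\ell$, \eqref{eq:BS} gives $\|1_QT^{(m)}\|_1\le C(\ell2^{-m})^{3/2}$.

For $2^m<\ell$, divide $Q$ into at most $C(\ell2^{-m})^3$ sets $B$, each lying in a $2^m$-cube. Given $x_0\in B$, expand $\|y-x_0\|^4$ in powers of $y-x$ and $x-x_0$. The powers of $y-x$ differentiate the symbol, so \eqref{eq:BS} gives
\[
\big\|1_BT^{(m)}\,\|\cdot-x_0\|^4\big\|_1\le C2^{4m}.
\]
Hence $\|1_BT^{(m)}1_{Q'}\|_1\le C(2^m/\ell)^4$, and $\|1_QT^{(m)}1_{Q'}\|_1\le C2^m/\ell$.

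Summing over $m$ gives $\|1_QT_a1_{Q'}\|_1\le C$. Now fix $x_0\in Q$. Divide $Q'$ into six parts, on each of which $\pm(y-x_0)_i\ge d$ for one sign and one coordinate $i$. On that part take $a=\mp\frac12c\kappa e_i$. Then $e^{a\cdot(y-x_0)}\le e^{-c\kappa d/2}$ there, while $e^{-a\cdot(x-x_0)}\le C$ on $Q$. This proves (b).

\emph{3. The averaged Green's function.} Suppose that $\Gav(E;0,n)=O(e^{-\kappa'\|n\|})$ with $\kappa'>\kappa$. Then its symbol $\widehat G_{\rm av}$ is analytic for $\|\Ip p\|<\kappa'$. The identity
\[
(\sigma\widehat G_{\rm av}-1)(\sigma\hat g-1)=1
\]
extends to this domain. At $k=(0,i\kappa,0)$ we have $u=v=0$, and $(u,v,k_3)$ are local coordinates. As this point is approached along $v=0$, \eqref{eq:twopole} gives $\hat g\to\infty$, so that $\sigma\widehat G_{\rm av}-1\to0$. Along $u=0$, however, $\hat g=h$ stays bounded, so that $\sigma\widehat G_{\rm av}-1\not\to0$. This is a contradiction. \qed

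\subsection{Proof of Proposition \ref{prop:above}}

(a) By \eqref{eq:img} and \eqref{eq:ident}, $\Phi^*\Phi$ has the symbol $|\hat g|^{-2}\sum_j|s_j|^{-2}$. This is bounded below for bounded $z$, because $|\hat g|\le C(1+\max_j|s_j|^{-1})$ by \eqref{eq:ewald}.

Next, $\widehat G_{\rm av}=\hat g/(\sigma\hat g-1)$ is bounded by $1/\lambda$. By dominated convergence,
\[
\lim_{\eta\downarrow0}\big(-\Ip\Gav(z;0,0)\big)=\int_{[-\pi,\pi]^3}\frac{\lambda\,\hat g(E,p)^2}{|\sigma\hat g(E,p)-1|^2}\,\frac{dp}{(2\pi)^3}.
\]
The integral is positive. Indeed, $\hat g(E,\cdot)$ has nonzero Fourier coefficients if $E<0$, and it is unbounded if $E\ge0$.

(b) Write $p=(\pi+k,q)$, with $k\in\R$ and $q\in\R^2$, and let $\theta$ be the polar angle of $q$. Put $u=\pi^2+k^2+\|q\|^2-E$ and $v=2\pi k$. The circle $\{u=v=0\}$ lies on the spheres with $j=0$ and $j=e_1$. It meets the other spheres in only finitely many points. Near any other point of the circle,
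\[
\hat g(z,p)=h(z,p)+\frac{2(u-i\eta)}{(u-i\eta)^2-v^2},
\]
with $h$ analytic. Let $h_0(\theta)\in\R$ be the value of $h$ on the circle at $\eta=0$.

Set $r=\eta^{1/5}$, $k=rk'$, and $u=r^2u'$. As $\eta\to0$,
\[
\hat g\to h_0(\theta)-\frac{u'}{2\pi^2k'^2},
\]
uniformly for $k'\in[1,2]$, bounded $u'$, and $\theta$ in a small arc. The corresponding limit of $\widehat G_{\rm av}$ is smooth and is not constant in $u'$. Also $dp=\frac12\,dk\,du\,d\theta$. We can therefore choose $a_1\in C_c^\infty(1,2)$, $a_2\in C_c^\infty(\R)$ with $\int a_2=0$, and a smooth $a_3$ supported in a small arc, such that
\[
\phi_r(p)=r^{-3}a_1(k/r)\,a_2(u/r^2)\,a_3(\theta)
\]
satisfies $|\int\widehat G_{\rm av}\,\phi_r\,dp|\ge c_0>0$ for small $\eta$. With $f(x)=\int\phi_r(p)e^{-ip\cdot x}dp$, this reads
\begin{equation}\label{eq:pair}
\Big|\sum_x\Gav(z;0,x)f(x)\Big|\ge c_0 .
\end{equation}

We claim that
\begin{equation}\label{eq:fbounds}
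\|f\|_{\ell^\infty}\le Cr,\qquad\|f\|_{\ell^1}\le Cr^{-4}.
\end{equation}
Write $x=(x_1,x_\perp)$, and let $J(y)=\int a_3(\theta)e^{-iy\cdot(\cos\theta,\sin\theta)}d\theta$. Then
\[
f(x)=\frac12\iint a_1(k')a_2(u')e^{-i(\pi+rk')x_1}\,J\Big(\sqrt{E-\pi^2+r^2(u'-k'^2)}\;x_\perp\Big)\,dk'du' .
\]
By stationary phase, $|J(y)|+|\nabla J(y)|\le C\langle y\rangle^{-1/2}$. Since $\int a_2=0$, we may subtract from $J$ its value at $u'=0$. This gives
\[
|f(x)|\le C\langle x_\perp\rangle^{-1/2}\min(1,r^2\|x_\perp\|)\le Cr .
\]
For the second bound, note that $\phi_r$ is supported on a set of measure $O(r^3)$, and that $|\partial_k^m\partial_q^\beta\phi_r|\le Cr^{-3-m-2|\beta|}$. Let $W(x)=1+r^2x_1^2+r^4\|x_\perp\|^2$. Plancherel's theorem gives $\|Wf\|_{\ell^2}\le Cr^{-3/2}$, while $\|W^{-1}\|_{\ell^2}\le Cr^{-5/2}$. This proves \eqref{eq:fbounds}.

By \eqref{eq:fbounds}, if $c$ and $\eta$ are small, the site $x=0$ and the sites with $|\Gav(z;0,x)|<cr^4$ contribute at most $c_0/2$ to \eqref{eq:pair}. Hence $Cr\sum_{x\in\Omega_\eta}|\Gav(z;0,x)|\ge c_0/2$. \qed

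\section{Some basic estimates for Cauchy variables}\label{app:cauchy}

\begin{proof}[Proof of Lemma \ref{lem:cauchy}]
(a) This follows from $-\Ip G^N=(G^N)^*(\lambda1_N+\Ip A)G^N$.

(b) For $u\in\ell^2(D\setminus N)$, part (a) gives
\[
\|Su\|^2=\|u\|^2+4\lambda\Ip\langle u,G^{N\cup D}u\rangle+4\lambda^2\|1_{D\setminus N}G^{N\cup D}u\|^2\le\|u\|^2 .
\]
The formula for $G^N$ is the Woodbury identity for the perturbation $(\omega-\sigma)1_{D\setminus N}$, combined with $(\omega_n-\sigma)^{-1}=(Z_n^{-1}-1)/2i\lambda$.

(c) The function $-\Ip\langle u,G^Nu\rangle$ is nonnegative and harmonic in each of the variables $Z_n$, $n\in D\setminus N$, on the open polydisc. By Fatou's lemma, its average over the torus is at most its value at $Z=0$. That value is $-\Ip\langle u,G^{N\cup D}u\rangle\le\|u\|^2/\lambda$. Now apply (a).

(d) Let $W$ be a contraction and $u\ne0$. The function $f(\zeta)=\langle u,(1-\zeta W)^{-1}u\rangle$ has positive real part in the unit disc. Hence $|f|^\nu\le\operatorname{Re}(f^\nu)/\cos(\pi\nu/2)$, and the mean of $|f|^\nu$ over the unit circle is at most $C\|u\|^{2\nu}$.

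The matrices $Z$ and $\zeta Z$ have the same law when $|\zeta|=1$. Taking $W=ZS$, polarizing, and rescaling, we get
\begin{equation}\label{eq:scalar}
\E_D|\langle u,Xv\rangle|^\nu\le C(\lambda\|u\|\|v\|)^\nu
\end{equation}
for all vectors $u,v$ that do not depend on $Z$.

Let $h,h'$ be independent standard Gaussian vectors. The Khintchine--Kahane inequality, applied in $h$ and then in $h'$, gives $\|M\|_2^\nu\le C\,\E_{h,h'}|\langle h,Mh'\rangle|^\nu$ for every matrix $M$, with $C$ independent of its size. Take $M=UXV$, and apply \eqref{eq:scalar} with $u=U^*h$ and $v=Vh'$. The claim follows, since $\E\|U^*h\|^\nu\le\|U\|_2^\nu$ and $\E\|Vh'\|^\nu\le\|V\|_2^\nu$.

(e) Replace $\omega_n$ by $\sigma$ outside a finite cube. The entries of $G^N$ are then bounded analytic functions of finitely many variables $Z_n$, and they equal the entries of $\Gav$ at $Z=0$. So both assertions hold, by the mean value property and by subharmonicity. As the cube increases to $\Z^3$, these operators are uniformly bounded and converge strongly to $G^N$. Dominated convergence and the reverse Fatou lemma complete the proof.
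\end{proof}

\end{document}
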